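# Varieties of maximal degree connected by curves of a given degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective variety of dimension $n$ connected by covering families of curves of degree at most $d$. We show that its degree is at most $n!\,d^n$ and determine all cases of equality: up to normalization, they are the products of a complete flag variety and curves. No assumption is made on the singularities of $X$ or on the genera of the curves. We also show that a smooth variety connected by lines is a complete flag variety once its degree is close to $n!$.

## 1 Introduction

Landsberg proved that if finitely many lines pass through a general point of an $n$-dimensional variety, there are at most $n!$ of them ([La]). Hwang obtained a uniform bound for curves of any degree. He derived it from the following result, whose proof adapts [EKL] and [HK].

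**Theorem 1 ([Hw, Proposition 8])** *If the curves of degree $d$ on an $n$-dimensional variety $X\subset\mathbf P_N$ generate a foliation of rank $n$, then $\deg X\le (nd)^n$.*

Unlike Landsberg's bound, this one comes with no extremal example. Two questions arise.

**Question 1** What is the best bound, and which varieties attain it?

**Question 2** What can be said about varieties which nearly attain it?

Say that $X$ is *connected by curves of degree at most $d$* if no non-constant rational function is constant along all covering families of such curves. The hypothesis of Theorem 1 implies this condition. Our main result answers Question 1.

**Theorem 2** *Let $L$ be an ample line bundle on a projective variety $X$ of dimension $n$, connected by curves of $L$-degree at most $d$. Then $L^n\le n!\,d^n$. Equality holds if and only if the normalization of $X$, with the pull-back of $L$, is*
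$$(G/B\times C_1\times\cdots\times C_r,\;\; d\rho\boxtimes L_1\boxtimes\cdots\boxtimes L_r).$$
*Here $G/B$ is a complete flag variety, possibly a point, and $\rho=-K_{G/B}/2$. The $C_i$ are smooth curves of positive genus, $\deg L_i=d$, and $r\ge0$.*

In particular, the varieties of largest degree connected by lines are the complete flag varieties, up to normalization. For Question 2 we prove a gap theorem.

**Theorem 3** *Let $X\subset\mathbf P_N$ be a smooth variety of dimension $n$ connected by lines. If*
$$\deg X>\Big(1-\frac1{36\sqrt n}\Big)\,n!,$$
*then $(X,\mathcal O(1))\cong(G/B,\rho)$.*

**Example 1** For $n\ge3$, projecting the Segre variety $(\mathbf P_1)^n$ from one of its points gives a variety of degree $n!-1$ connected by lines. So Theorem 3 needs smoothness.

**Example 2** The product of the quintic del Pezzo threefold with $(\mathbf P_1)^{n-3}$ has degree $\frac56 n!$. We do not know whether the factor in Theorem 3 can be replaced by $5/6$.

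Threefolds with several lines through a general point were classified in [MP]. Flag varieties have been characterized by their $\mathbf P_1$-fibrations in [OSWW] and [OSW], and by numerical conditions on extremal rays in [Wa]. These characterizations assume smoothness and the existence of enough extremal rays. We deduce both from the degree, and then apply [OSW].

The proofs go as follows. In characteristic $p$, a section of a line bundle of small degree on the curves is determined by its restriction to a Frobenius neighborhood of one point (Section 2). This gives the inequality. In the extremal case for rational curves, it forces a Frobenius direct image to be almost trivial, which leads to $G/B$ (Sections 3 and 4). For arbitrary curves, we rescale at a general point to get a model with rational curves, necessarily $G/B$. Abel's theorem then shows that each curve of positive genus splits off as a factor (Section 5). Theorem 3 is proved in Section 6.

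The approach is suggested by the theorem of Andersen and Haboush that the Frobenius direct image of $(p-1)\rho$ on $G/B$ is trivial ([An], [Ha]). Frobenius neighborhoods were used to measure local positivity in [MS]. The special role of $G/B$ for the $F$-signature of Fano varieties appears in [Pa].

**Notation and Conventions**

1. Varieties are irreducible and complex, except after reduction mod $p$. The volume of a $\mathbf Q$-divisor is $\operatorname{vol}(D)=\lim n!\,h^0(kD)/k^n$, over sufficiently divisible $k$.

2. A *covering family* consists of a smooth projective family of connected curves $\pi:U\to T$ over a smooth variety and a dominant, generically finite morphism $e:U\to X$. We require that general fibers map birationally onto distinct curves. A larger family is replaced by its subfamilies of this kind. After shrinking $T$, a covering family passes to any projective birational model.

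3. Covering families *connect* $X$ if every rational function constant on their general members is constant. Finitely many of them then suffice, and we fix such a finite set.

4. To *reduce mod $p$* is to spread out the finitely many objects under discussion and pass to a general geometric fiber of large characteristic $p$. We keep the same notation for the reductions. The letter $q$ denotes a large power of $p$ with $q-1$ sufficiently divisible, and $o(\cdot)$ refers to $q\to\infty$ with $p$ fixed.

5. $\mathrm{Fr}$ is the $q$-th power Frobenius, and $I^{[q]}$ is the ideal generated by $q$-th powers of elements of $I$. For a line bundle $M$, the fiber of $\mathrm{Fr}_*M$ at $x$ is $M/\mathfrak m_x^{[q]}M$. It has dimension $q^n$ if $x$ is a smooth point.

## 2 A bound from Frobenius neighborhoods

In this section $X$ is smooth, projective and connected by families $(\pi_i:U_i\to T_i,\ e_i)$ with general members $C_i$. Choose any non-empty open sets $U_i^o\subset U_i$ on which $e_i$ is étale. Then $R_i=U_i^o\times_{T_i}U_i^o$ has two smooth maps to $X$. For a word $w=(i_1,\dots,i_\ell)$, the scheme
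$$R_w=R_{i_1}\times_X\cdots\times_XR_{i_\ell}$$
parametrizes chains of curves. The first proposition is standard (compare [Ko, IV.4]).

**Proposition 1** *For some $w$, the end point map $R_w\to X\times X$ is dominant.*

*Proof.* Consider the closures of images of irreducible subvarieties of the $R_w$. Among those containing the diagonal, choose one, $\Gamma$, of maximal dimension.

Every component of $\Gamma\times_XR_i$ dominates $\Gamma$. The closure of its end point image contains $\Gamma$, because the last step of a chain may be stationary. By maximality this closure equals $\Gamma$. By induction, $\Gamma\times_XR_v$ maps into $\Gamma$ for every word $v$.

Hence the fibers satisfy $\Gamma_y\subset\Gamma_x$ for general $(x,y)\in\Gamma$. They have the same dimension and degree, so they are equal. Since $\Gamma$ contains the image of each $R_i$, the rational map $x\mapsto[\Gamma_x]$ is constant along all the families. It is therefore constant, and $x\in\Gamma_x$ gives $\Gamma_x=X$. $\Box$

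**Proposition 2** *Reduce mod $p$, and let $x$ be a general point. If a line bundle $M$ satisfies $M\cdot C_i<q$ for all $i$, then $H^0(X,M)\to M/\mathfrak m_x^{[q]}M$ is injective.*

*Proof.* Let $(u,u')\in R_i$ lie over $t\in T_i$, and suppose a section $s$ lies in $\mathfrak m_{e_i(u)}^{[q]}M$. Restrict $e_i^*s$ to the thickened curve over $\operatorname{Spec}\mathcal O_{T_i}/\mathfrak m_t^{[q]}$. Near $u$, this restriction is divisible by the $q$-th power of a fiber coordinate.

If the restriction were non-zero, its $\mathfrak m_t$-adic leading term would give a non-zero section of $M$ on $\pi_i^{-1}(t)$ with a zero of order at least $q$. This is impossible. So the restriction vanishes, and $s\in\mathfrak m_{e_i(u')}^{[q]}M$ because $e_i$ is étale at $u'$.

Thus a section in the kernel vanishes at the end of every chain from $x$. These end points are dense by Proposition 1, whose conclusion persists mod $p$. $\Box$

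**Proposition 3** *Let $D$ be a $\mathbf Q$-divisor with $D\cdot C_i\le1$ for all $i$. Then $\operatorname{vol}(D)\le n!$. If equality holds, $K_X+2D$ is pseudo-effective.*

*Proof.* Put $M=(q-1)D$. Proposition 2 and semicontinuity give $h^0(M)\le q^n$, both mod $p$ and over $\mathbf C$. This proves the inequality.

Assume equality. By [BDPP], it suffices to show $(K_X+2D)\cdot C\ge0$ for a general member $C$ of any covering family. Reduce this family mod $p$ too, and put $\mathcal E=\mathrm{Fr}_*M$. The bundle $\mathrm{Fr}^*\mathcal E$ is filtered by the truncated symmetric powers of $\Omega_X$ tensored with $M$. Hence
$$c_1(\mathcal E)\equiv q^{n-1}(q-1)(D+K_X/2).$$

Choose a very ample $A$ with $A+D$ ample. By Serre vanishing, $\mathcal E((n+1)A)$ is $0$-regular for large $q$, so it is globally generated. By Proposition 2, $\mathcal E|_C$ has a trivial subsheaf of corank $o(q^n)$. The quotient is generated after twisting by $(n+1)A$. Therefore $\deg\mathcal E|_C\ge-o(q^n)$, which gives the claim. $\Box$

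We need two facts about volumes.

**Lemma 1** *Let $D$ be a big $\mathbf Q$-divisor and $\Gamma$ a pseudo-effective $\mathbf Q$-divisor.*

*(i) If $\operatorname{vol}(D+s\Gamma)$ is bounded as $s\to\infty$, then $\Gamma$ is numerically equivalent to an effective $\mathbf Q$-divisor.*

*(ii) If $\Gamma$ is effective and $\operatorname{vol}(D+\Gamma)=\operatorname{vol}(D)$, then $H^0(kD)=H^0(kD+k\Gamma)$ whenever these divisors are integral.*

*Proof.* Part (ii) is [FKL, Theorem A]. A divisor defining a birational map satisfies $h^0\le\operatorname{vol}+n$. So in (i), $h^0(\lfloor m\Gamma\rfloor+A)$ is bounded in $m$ for every ample $A$. By [Na, V.1.12], $\Gamma$ is numerically equivalent to its negative part $N_\sigma(\Gamma)$. The latter has rational coefficients because its components are numerically independent. $\Box$

## 3 Fano varieties of nearly maximal degree

**Proposition 4** *Let $Y$ be a normal variety in characteristic $p$ whose regular functions are constant. Let $M$ be a line bundle with $2M\sim(1-q)K_Y$, and let $V\subset H^0(M)$ inject into $M/\mathfrak m_x^{[q]}M$ at a smooth point $x$.*

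*Then $\mathrm{Fr}_*M$ carries a symmetric bilinear form which is perfect on the smooth locus and takes constant values on $V$. Moreover $\mathrm{Fr}_*M$ has a trivial direct summand of rank at least $2\dim V-q^n$.*

*Proof.* The form is multiplication followed by the trace $\mathrm{Fr}_*\mathcal O((1-q)K_Y)\to\mathcal O_Y$. It is perfect on the smooth locus by duality for Frobenius. Its values on $V$ are regular functions, hence constants.

Evaluation at $x$ shows that its rank on $V$ is at least $2\dim V-q^n$. If $V'$ is a complement to the radical, the composition $V'\otimes\mathcal O\to\mathrm{Fr}_*M\to V'^*\otimes\mathcal O$ is an isomorphism. $\Box$

For the rest of this section, $Y$ is a normal complex projective variety with $H=-K_Y/2$ ample and $\mathbf Q$-Cartier. We assume that $Y$ is connected by families of rational curves of $H$-degree $1$. The case $n=1$ is trivial, so let $n\ge2$. Put $\theta=H^n/n!$.

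After reduction mod $p$, put $M=(q-1)H$ and $\mathcal E=\mathrm{Fr}_*M$. Proposition 2, applied on a resolution, and Proposition 4 show that
$$\mathcal E\text{ has a trivial summand of rank at least }(2\theta-1-o(1))\,q^n.\tag{1}$$

**Proposition 5** *If $\theta=1$, then $Y$ is smooth, and $H\cdot C\ge\operatorname{mult}_yC$ for every rational curve $C$ and every $y\in C$.*

*Proof.* The $F$-signature of a local ring is the limit of $q^{-n}$ times the largest rank of a free summand of its Frobenius direct image. This limit exists, and it equals $1$ only for regular rings ([HL], [Tu]). By (1), it equals $1$ at every point of the reduction of $Y$. So a general reduction is smooth, and hence so is $Y$.

For the second claim we use an estimate of the kind found in [dFKL]. Suppose $H\cdot C<m=\operatorname{mult}_yC$, and fix $\delta>0$ with $H\cdot C<(1-\delta)m$. Let $\tilde Y$ be the blow-up at $y$, with exceptional divisor $E$. Let $f:\mathbf P_1\to\tilde Y$ normalize the proper transform of $C$, and let $\mu\ge1$ bound the degrees of the summands of $f^*\Omega_{\tilde Y}$. Reduce mod $p$.

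Take a section of $M$ of order exactly $j\ge(1-\delta)q$ at $y$. Let $a$ be the multiplicity of its proper transform along $f(\mathbf P_1)$. Its Taylor term of order $a$ is a non-zero section of $f^*(M-jE)\otimes\operatorname{Sym}^af^*\Omega_{\tilde Y}$. Thus
$$(q-1)H\cdot C-jm+a\mu\ge0.$$
So $a\ge cq$ for a fixed $c$ with $0<c<1-\delta$.

The leading form of the section therefore has multiplicity at least $cq$ at a fixed point of $E\cong\mathbf P_{n-1}$. Summing over $(1-\delta)q\le j<q$, we find that the cokernel of $H^0(M)\to M/\mathfrak m_y^qM$ has dimension at least $c'q^n$, with $c'>0$. But $\mathfrak m_y^{[q]}\subset\mathfrak m_y^q$, so (1) makes this dimension $o(q^n)$. $\Box$

**Proposition 6** *Suppose $Y$ is smooth and contains a smooth rational curve $C$ with $H\cdot C=1$ and non-trivial normal bundle. Then $\theta\le1-1/(36\sqrt n)$.*

*Proof.* Let $I$ be the ideal of $C$, and write $I/I^2=\bigoplus_{i=1}^{n-1}\mathcal O(c_i)$. Then $\sum c_i=0$, and $b=\sum_{c_i>0}c_i$ is positive. Set $w_i=2$ if $c_i>0$, and $w_i=1$ otherwise. Reduce mod $p$.

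The $I$-adic filtration of $\mathcal E|_C=\mathrm{Fr}_*(M/I^{[q]}M)$ has graded pieces that are sums of the bundles
$$\mathrm{Fr}_*\mathcal O_C(q-1+c\cdot j),\qquad j\in\{0,\dots,q-1\}^{n-1}.\tag{2}$$
Such a bundle has rank $q$ and degree $c\cdot j$. Its summands have degree at least $\lfloor c\cdot j/q\rfloor\ge-b$.

Let $\nu$ be the number of negative summands of $\mathcal E|_C$. Each has degree at least $-b$, so every quotient of $\mathcal E|_C$ has degree at least $-b\nu$. By self-duality there are also $\nu$ positive summands. Hence (1) gives
$$\nu\le(1-\theta+o(1))q^n.\tag{3}$$

We now construct a quotient of very negative degree. Take local generators $y_i$ of $I$ adapted to the splitting, and give $y_i$ weight $w_i$. The resulting filtration is independent of choices, since $I^2$ has weight at least $2$. Dividing by the monomials of weight at least $\frac{q-1}2\sum w_i$ gives a quotient $\mathcal G$ of $\mathcal E|_C$. It is filtered by the bundles (2) with $w\cdot j<\frac{q-1}2\sum w_i$.

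Let $u_i$ be independent random variables, uniform on $[-\frac12,\frac12]$, and put $S=\sum w_iu_i$. Number the indices so that $w_1=2$ and $w_2=1$. By $\sum c_i=0$ and symmetry,
$$\lim q^{-n}\deg\mathcal G=\mathbb E\Big[\sum c_iu_i\,\mathbf 1_{S<0}\Big]=-b\gamma,\qquad\gamma=\mathbb E[(u_1-u_2)\mathbf 1_{S>0}].$$
With (3), this gives $1-\theta\ge\gamma$.

Put $u=u_1-u_2$ and $S'=S-u/2$. Conditional on $u$, the variable $S'$ is a sum of independent symmetric uniform variables. So it is symmetric and unimodal, with variance at most $\frac34+\frac{n-3}3\le\frac n3$. By Chebyshev's inequality, $|S'|<\sqrt n$ has conditional probability at least $2/3$. By unimodality, $|S'|<|u|/2$ then has conditional probability at least $|u|/(3\sqrt n)$. Therefore
$$\gamma=\tfrac12\,\mathbb E\big[\,|u|\,\mathbf 1_{|S'|<|u|/2}\big]\ge\frac{\mathbb E[u^2]}{6\sqrt n}=\frac1{36\sqrt n}.\qquad\Box$$

**Proposition 7** *Suppose $Y$ is smooth, and every rational curve of $H$-degree at most $1$ is smooth of degree $1$ with trivial normal bundle. Then $Y\cong G/B$, and each given family consists of fibers of the $\mathbf P_1$-fibration attached to a simple root. In particular this holds if $\theta=1$.*

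*Proof.* Take the closure of one family in the Hilbert scheme. The cycle underlying any member has rational components and total degree $1$. So it is a smooth rational curve with trivial normal bundle, and the Hilbert polynomial rules out embedded points.

The universal family is therefore smooth, proper and étale over $Y$. Since a Fano manifold is simply connected, it is isomorphic to $Y$. Thus each family defines an elementary contraction which is a smooth $\mathbf P_1$-fibration. By Proposition 1 and [Ko, IV.3.13.3], the classes of the fibers span $N_1(Y)$.

By [OSW, Theorem A.1], a projective manifold is a complete flag variety if $N_1$ has a basis of $K$-negative extremal classes whose contractions are smooth $\mathbf P_1$-fibrations. This proves the first claim. The last one follows from Propositions 5 and 6. $\Box$

## 4 The case of rational curves

Section 5 will need this case for divisors not known to be nef.

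**Proposition 8** *Let a smooth projective variety $X$ be connected by families of rational curves $C_i$. Let $D$ be a $\mathbf Q$-divisor with $D\cdot C_i\le1$ and $\operatorname{vol}(D)=n!$. Then the section ring of $D$ is finitely generated, and its polarized $\operatorname{Proj}$ is $(G/B,\rho)$. The $C_i$ become fibers of the fibrations attached to simple roots.*

*Proof.* Call an effective $\mathbf Q$-divisor *null* if it has degree $0$ on all $C_i$. By Proposition 3 and Lemma 1 (ii), adding a null divisor to $D$ changes neither its volume nor its sections. General members of the families miss a null divisor. So by Proposition 1, regular functions on its complement are constant, also mod $p$.

*Step 1: the canonical class.* By Proposition 3, $K_X+2D$ is pseudo-effective. Since $C_i$ is free, $K_X\cdot C_i\le-2$. It follows that $K_X\cdot C_i=-2$ and $D\cdot C_i=1$. The same holds on every higher smooth model, so exceptional divisors over $X$ are null.

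Proposition 3 bounds $\operatorname{vol}(D+s(K_X+2D))$. As $X$ is rationally connected, Lemma 1 (i) gives
$$K_X+2D\sim_{\mathbf Q}\Gamma,\qquad\Gamma\text{ null}.$$

*Step 2: an inequality for valuations.* Let $v$ be the order along a prime divisor $E$ over $X$, and $a(v)$ its log discrepancy. Let $\sigma(v)$ and $\tau(v)$ be the infimum and supremum of $v(D')$ over effective $D'\sim_{\mathbf Q}D$. We claim that
$$\sigma(v)+\tau(v)\le a(v)+v(\Gamma).\tag{4}$$

Reduce mod $p$ together with $E$, and apply Proposition 4 to $X\setminus\Gamma$ and $V=H^0(X,(q-1)D)$. Fix $t<\tau(v)$. By semicontinuity, the sections of order at least $(q-1)t$ form a subspace of dimension at least $cq^n$, with $c>0$. Those of order at least $(q-1)\sigma(v)$ form a subspace of dimension $(1-o(1))q^n$.

These dimensions add up to more than $q^n$, so the two subspaces are not orthogonal. We get sections $s,s'$ whose product has non-zero constant trace. As a rational section of $\omega^{1-q}$, this product has order at least
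$$(q-1)\big(t+\sigma(v)-v(\Gamma)-a(v)+1\big)$$
along $E$. The order is at most $q-1$, for otherwise the trace would vanish on $E$. Letting $t\to\tau(v)$ proves (4).

*Step 3: finite generation.* Let $\mathfrak b_k$ be the base ideal of $|kD|$. By [Lz, Theorem 11.2.21], there is an effective divisor $Z$ with $\mathcal J(\|kD\|)\cdot\mathcal O(-Z)\subset\mathfrak b_k$ for large divisible $k$. Subadditivity of multiplier ideals then gives $v(\mathfrak b_k)\le k\sigma(v)+v(Z)$ for every $v$.

Write $D\sim_{\mathbf Q}A+\Theta$ with $A$ ample and $\Theta$ effective. Choose $k\ge2$ so large that $A-Z/k$ is ample. Then $\tau(v)>v(\Theta)+v(Z)/k$, so (4) gives
$$v(\Theta)+v(\mathfrak b_k)/k-v(\Gamma)<a(v)\quad\text{for all }v.$$
Take general members $D_k\in|kD|$ and $A'\sim_{\mathbf Q}A$, the latter with small coefficients. On a log resolution $\tilde X$, the pull-back of $K_X+\Theta+A'+D_k/k-\Gamma$ has the form
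$$K_{\tilde X}+\Delta^+-\Delta^-\sim_{\mathbf Q}0.$$
Here $(\tilde X,\Delta^+)$ is klt, $\Delta^+$ is effective and big, and $\Delta^-$ is null.

By [BCHM], a klt pair with big boundary and pseudo-effective log canonical class has a good minimal model. Let $X'$ be such a model of $(\tilde X,\Delta^+)$. Only components of $\Delta^-$ are contracted, so the section ring of $D$ is unchanged on $X'$. Since $\Delta^-$ has Iitaka dimension $0$, the log canonical class of the model is $\mathbf Q$-trivial. Thus $X'$ is of Fano type, and all its section rings are finitely generated ([BCHM, Corollary 1.3.2]).

*Step 4: the ample model.* Let $(Y,H)$ be the polarized $\operatorname{Proj}$ of the section ring. Pass to a model of $X$ which maps to $Y$. The pull-back of $H$ satisfies the hypotheses on $D$, so Step 1 gives $K_X+2H\sim_{\mathbf Q}\Gamma'$ with $\Gamma'$ null.

The derivative of $\operatorname{vol}(H+s\Gamma')$ at $s=0$ is $nH^{n-1}\cdot\Gamma'$ by [BFJ]. It vanishes, so $\Gamma'$ is exceptional over $Y$. Hence $K_Y+2H\sim_{\mathbf Q}0$, and Proposition 7 applies with $\theta=1$. $\Box$

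## 5 Proof of Theorem 2

The inequality is Proposition 3 for $D=L/d$ on a resolution. Weyl's formula gives $h^0(G/B,k\rho)=(k+1)^{\dim G/B}$, so the listed products attain equality. They are connected by the curve factors and by the fibers attached to simple roots, all of degree $d$.

Assume from now on that $L^n=n!\,d^n$. We use induction on $n$, the case $n=1$ being clear. Replace $X$ by a resolution, so that $L$ is semiample and big.

Over a small general open set $\Omega\subset X$, each sheet of each $e_i$ defines a foliation by curves. Index these sheets by $\alpha$, and choose a nowhere vanishing holomorphic generator $\xi_\alpha$ of each foliation. Write $C_\alpha(x)$ for the corresponding complete smooth curve through $x$, and $C_\alpha$ for its class.

We may assume the $\xi_\alpha$ are pairwise non-proportional at each point. We may also assume that their iterated brackets span every tangent space of $\Omega$. Otherwise the chains of Proposition 1 would stay in the leaves of a proper foliation.

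Fix any $x\in\Omega$. We use privileged coordinates at $x$ ([Be, §§4–5]; the construction is algebraic and works over $\mathbf C$). These are coordinates $z_i$ with positive integer weights such that
$$\xi_\alpha=\hat\xi_\alpha+(\text{terms of weight}\ge0),$$
where the $\hat\xi_\alpha$ are homogeneous of weight $-1$ and their brackets span the tangent space at $0$. Let $\delta_\epsilon$ be the weighted dilation, $v$ the weighted order, and $\hat g$ the initial form of a function $g$.

Each $\hat\xi_\alpha$ generates an algebraic action of the additive group on $\mathbf C^n$, and sends some linear form to $1$. Let $\deg_\alpha f$ be the degree of a polynomial $f$ on a general orbit.

**Lemma 2** *If $g$ is a local equation of an effective divisor $D$ on $X$, then $\deg_\alpha\hat g\le D\cdot C_\alpha$.*

*Proof.* As $\epsilon\to0$, we have $\epsilon^{-v(g)}g\circ\delta_\epsilon\to\hat g$ and $\epsilon\,\delta_\epsilon^*\xi_\alpha\to\hat\xi_\alpha$, uniformly on compact sets. By Hurwitz's theorem, the zeros of $\hat g$ on the orbit of a general point $y$ give as many intersections of $D$ with $C_\alpha(\delta_\epsilon y)$, counted with multiplicity. $\Box$

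Let $P_j$ be the space of polynomials with $\deg_\alpha\le j$ for all $\alpha$. By Lemma 2, the initial forms of sections of $kL$ span a subspace $I_k\subset P_{dk}$ of dimension $h^0(kL)$.

**Proposition 9** *The space $\mathbf C^n$ is the big cell of a flag variety $G/B$, with $P_j=H^0(G/B,j\rho)$. The indices $\alpha$ correspond bijectively to the simple roots, and $\hat\xi_\alpha$ is tangent to the fibration attached to $\alpha$.*

*Proof.* Choose a smooth compactification of $\mathbf C^n$ on which each valuation $-\deg_\alpha$ is the order along a boundary divisor. A general orbit closure of $\hat\xi_\alpha$ meets the boundary once, transversally, on that divisor. These orbit closures connect the compactification.

Let $D_0$ have coefficient $1$ on these boundary divisors and a large coefficient on the others, which are null. Elements of $I_k$ have degree $O(k)$, so $I_k\subset H^0(dkD_0)$. Hence $\operatorname{vol}(D_0)=n!$, and $H^0(jD_0)=P_j$ by Lemma 1 (ii). Proposition 8 gives $\operatorname{Proj}\bigoplus P_j\cong G/B$.

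The non-vanishing locus of $1\in P_1$ is $\mathbf C^n$. The dilations act on $G/B$, and $\mathbf C^n$ is the attracting set of the fixed point $0$. So it is a big cell. Distinct $\alpha$ give distinct simple roots, since the vectors $\hat\xi_\alpha(0)=\xi_\alpha(x)$ are non-proportional. Every simple root occurs, since the orbits connect. $\Box$

We record what this says about polynomials. The number $\deg_\alpha f$ is the pole order of $f$ along the boundary divisor dual to the simple root $\alpha$. So the polynomials with $\deg_\alpha\le\lambda_\alpha$ form the irreducible representation $H^0(G/B,\sum\lambda_\alpha\omega_\alpha)$, where the $\omega_\alpha$ are the fundamental weights. Simple roots have dilation weight $1$.

Let $\Delta_\alpha$ span the part of highest dilation weight in $H^0(\omega_\alpha)$, and let $h_\alpha$ be that weight. Then:

(a) $\Delta_\alpha$ is irreducible, and $\deg_\beta\Delta_\alpha$ is $1$ for $\beta=\alpha$ and $0$ otherwise.

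(b) A non-zero homogeneous polynomial with $\deg_\alpha\le\lambda_\alpha$ for all $\alpha$ has weight at most $\sum\lambda_\alpha h_\alpha$. Equality holds only for multiples of $\prod\Delta_\alpha^{\lambda_\alpha}$.

(c) If $h_\alpha=1$, then $H^0(\omega_\alpha)$ has dimension $2$, so $\alpha$ corresponds to a factor $\mathbf P_1$ of $G/B$.

**Proposition 10** *For each $x\in\Omega$ and each $\alpha$, there is a prime divisor $D\subset X$ with $D\cdot C_\alpha\ge1$ whose initial form at $x$ is $\prod_\beta\Delta_\beta^{D\cdot C_\beta}$.*

*Proof.* Let $E$ be the divisor over $X$ defining $v$, and put $\tau=d\sum h_\beta$. By Weyl's character formula, the weights of $P_j$ have generating function
$$\prod_{\gamma>0}\big(1+t^{\operatorname{ht}\gamma}+\cdots+t^{j\operatorname{ht}\gamma}\big).$$
The graded subspace $I_k\subset P_{dk}$ has codimension $o(k^n)$. Hence $\operatorname{vol}(L-(\tau-\epsilon)E)=c\,\epsilon^n$ for small $\epsilon>0$, with $c>0$.

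So $\Gamma=L-\tau E$ is pseudo-effective, and $\operatorname{vol}(L+s\Gamma)$ is bounded. By Lemma 1 (i), $L\equiv\sum n_jD_j$ on $X$, with $D_j$ prime, $n_j>0$ and $\sum n_jv(D_j)\ge\tau$. By Lemma 2 and (b),
$$\tau\le\sum_jn_jv(D_j)\le\sum_{j,\beta}n_j(D_j\cdot C_\beta)h_\beta=\sum_\beta(L\cdot C_\beta)h_\beta\le\tau.$$
Equality holds throughout, so every $D_j$ has the required initial form. At least one has positive degree on $C_\alpha$. $\Box$

If all the curves are rational, Proposition 8 proves the theorem. So fix $\alpha$ such that $C_\alpha$ has positive genus.

**Proposition 11** *At every $x\in\Omega$ we have $h_\alpha=1$. After shrinking $\Omega$, there is a holomorphic function $\phi$ with $\xi_\alpha\phi$ nowhere zero and $\xi_\beta\phi=0$ for all $\beta\ne\alpha$.*

*Proof.* Take $D$ from Proposition 10, and put $m=D\cdot C_\alpha$. For $x'$ near $x$, let $\Psi(x')$ be the class of $\mathcal O(D)|_{C_\alpha(x')}\otimes\mathcal O(-mx')$. This is a holomorphic section of the family of Jacobians.

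On the orbit $s\mapsto\exp(s\hat\xi_\alpha)y$ of a general point $y$, the initial form of $D$ has a single root, of multiplicity $m$, at
$$r(y)=-\Delta_\alpha(y)/(\hat\xi_\alpha\Delta_\alpha)(y).$$
By the proof of Lemma 2, all $m$ intersections of $D$ with $C_\alpha(\delta_\epsilon y)$ are reached from $\delta_\epsilon y$ by flowing along $\xi_\alpha$ for time $\epsilon\,r(y)+o(\epsilon)$.

Thus $\Psi(x)=0$, and near $x$ we may lift $\Psi$ to the Lie algebras of the Jacobians. For a holomorphic family $\eta$ of holomorphic $1$-forms on the curves, the Abel–Jacobi formula gives
$$\langle\Psi(\delta_\epsilon y),\eta\rangle=\epsilon\,m\,\eta(\xi_\alpha)(x)\,r(y)+o(\epsilon).\tag{5}$$

Since the genus is positive, we can choose $\eta$ with $\eta(\xi_\alpha)(x)\ne0$. The function $\langle\Psi,\eta\rangle$ is holomorphic, so (5) shows that $r$ is a polynomial of weight $1$. By (a), $\Delta_\alpha$ is a constant multiple of $r$. Hence $h_\alpha=1$. Applying (5) to all $\eta$ and using (a), we get
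$$\Psi(x)=0,\qquad(\xi_\beta\Psi)(x)=0\quad(\beta\ne\alpha).\tag{6}$$

The pairs $(x,D)$ with $D\cdot C_\alpha\ge1$ satisfying (6) form an analytic subset of $\Omega\times\operatorname{Div}(X)$. It has countably many components and maps onto $\Omega$. So over a smaller open set it has a holomorphic section $x\mapsto D(x)$. Regard $x\mapsto[\mathcal O(D(x))]$ locally as a map $\Phi$ to $H^1(X,\mathcal O)$.

Differentiate the identity $\mathcal O(D(x))|_{C_\alpha(x)}\cong\mathcal O(mx)$. By (6), $\xi_\beta\Phi$ restricts to zero in $H^1(C_\alpha(x),\mathcal O)$ for $\beta\ne\alpha$. The restriction of $\xi_\alpha\Phi$ is non-zero, because the Abel–Jacobi map is an immersion.

The kernel of $H^1(X,\mathcal O)\to H^1(C_\alpha(x),\mathcal O)$ is independent of $x$, being the $(0,1)$-part of the kernel on singular cohomology. Composing $\Phi$ with a suitable linear form vanishing on this kernel gives $\phi$. $\Box$

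**Proposition 12** *There is a morphism $X\to C$ to a smooth curve whose general fiber $F$ satisfies $F\cdot C_\alpha=1$ and is connected by curves of degree at most $d$. Exactly one member of the family of $C_\alpha$ passes through a general point.*

*Proof.* By Proposition 11 and (c), the brackets of the $\hat\xi_\beta$ with $\beta\ne\alpha$ span a hyperplane at $0$. So the brackets of the corresponding $\xi_\beta$ span the tangent spaces of the level sets of $\phi$, which we may assume connected. Chains of these curves from a given point thus fill an open part of its level set. They belong to an algebraic family, so the Zariski closure $F$ of a level set is a prime divisor.

Choose $x$ in the level set and smooth on $F$. The initial form of $\phi-\phi(x)$ is a multiple of $\Delta_\alpha$, and we may take this function as the coordinate $z_1$. Take $D$ from Proposition 10.

Suppose $D\ne F$. Restrict a local equation of $D$ to $\{z_1=0\}$; this does not decrease its weighted order. Apply the proof of Lemma 2 on this hypersurface, and then (b) for the complementary factor of $G/B$. We obtain
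$$v(D)\le\sum_{\beta\ne\alpha}(D\cdot C_\beta)h_\beta,$$
contrary to Proposition 10. So $D=F$, and its initial form is $\Delta_\alpha$. Thus $F\cdot C_\alpha=1$ and $F\cdot C_\beta=0$ for $\beta\ne\alpha$.

In particular no other sheet belongs to the family of $C_\alpha$, which proves the last claim. The remaining families preserve $\phi$, so they do not connect $X$. Take a non-constant rational function constant along them. Its Stein factorization is a rational map $X\dashrightarrow C$ whose general fibers are the divisors $F$.

This map has degree $1$ on $C_\alpha$. So $C$ has positive genus, and the map is a morphism. The other curves connect $F$ by the bracket condition. $\Box$

*Proof of Theorem 2.* Put $A=L|_F$. The divisor $kL-jF$ has no sections for $j>dk$, being negative on $C_\alpha$. Filtering sections by their order along $F$ gives
$$\operatorname{vol}(L-tF)\le n(d-t)A^{n-1}\qquad(t\le d).\tag{7}$$
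Also $A^{n-1}\le(n-1)!\,d^{n-1}$ by Proposition 3. Taking $t=0$ shows that this is an equality. So $(F,A)$ is extremal, and the right side of (7) equals $(L-tF)^n$.

We claim that $N=L-dF$ is nef. Work on the ample model of the semiample divisor $L+F$, which maps to $C$. There $L-tF$ is ample over a curve, so its asymptotic cohomology $\hat h^i$ vanishes for $i\ge2$. By (7) and Riemann–Roch, $\hat h^1$ vanishes too when $t\le d$.

By [dFKL], a divisor $D$ is ample if $\hat h^i(D-sD')=0$ for all $i>0$ and all small $s\ge0$, where $D'$ is a fixed ample divisor. With $D'=L+F$, this shows that $L-tF$ is ample for rational $t<d$. The claim follows.

Intersecting the curves $C_\alpha$ with one general fiber gives a rational retraction of $X$ onto that fiber. Blow up $X$ to make it a morphism, and write $A$ also for the pull-back of $A$. The chosen fiber becomes $\tilde F+R$, where $\tilde F$ is its proper transform and $R$ does not dominate the target of the retraction.

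We have $N\cdot C_\alpha=0$, so $N\cdot A^{n-1}=0$. Since $A$ is big on the fiber, $cA-R$ is $\mathbf Q$-effective for large $c$. As $N$ and $A$ are nef, it follows that $N\cdot A^{n-2}\cdot R=0$. Therefore
$$L\cdot A^{n-2}\cdot F=N\cdot A^{n-2}\cdot\tilde F=(n-1)!\,d^{n-1}.$$

The nef and big divisor $P=dF+A$ thus satisfies
$$P^n=P^{n-1}\cdot L=L^n=n!\,d^n.$$
Equality in the Khovanskii–Teissier inequality forces nef and big classes to be proportional ([BFJ, Theorem D]). So $L\equiv P$.

Both divisors are semiample, so they have the same ample model. This is the product of $C$ with the ample model of $(F,A)$, which has the required form by induction. On such a product, a line bundle numerically equivalent to an exterior product is itself one. $\Box$

## 6 Proof of Theorem 3

Let $H$ be the hyperplane class, and put $\theta=H^n/n!$. A general line $\ell$ in one of the connecting families has normal bundle $\bigoplus\mathcal O(b_i)$ with all $b_i\ge0$.

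Reduce mod $p$. By Proposition 2, sections of $(q-1)H$ inject into the sections on the thickening of $\ell$ defined by $I_\ell^{[q]}$. Filtering by powers of $I_\ell$ gives
$$h^0((q-1)H)\le\sum_{j\in\{0,\dots,q-1\}^{n-1}}\max(q-b\cdot j,\,0).$$
If some $b_i$ were positive, this would give $\theta\le1/2$. So all $b_i$ vanish, and $-K_X\cdot\ell=2$.

Lines degenerate only to lines. By Proposition 1 and [Ko, IV.3.13.3], the classes of the connecting families therefore span $N_1(X)$. Hence $X$ is Fano with $-K_X=2H$, and Section 3 applies.

The curves of $H$-degree at most $1$ are lines. Since $\theta>1-1/(36\sqrt n)$, Proposition 6 shows that all of them have trivial normal bundle. Proposition 7 gives $(X,H)\cong(G/B,\rho)$. $\Box$
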